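\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\mypar}[1]{\medskip\noindent{\bfseries #1.}~}
\newcommand{\eps}{\varepsilon}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Greedy}{\textsc{Greedy}}
\newcommand{\Lab}{\textsc{Label}}
\newcommand{\Halves}{\textsc{Halves}}
\DeclareMathOperator{\mad}{mad}
\DeclareMathOperator{\cost}{cost}

\title{Deterministic Graph Coloring via Pipelined Partitions\\ in Distributed Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study deterministic distributed algorithms for coloring an $n$-vertex graph
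of arboricity $\alpha$ and maximum degree $\Delta$. Barenboim and Elkin showed
that $O(\alpha^2)$ colors can be achieved in $O(\log n)$ rounds, and asked
whether significantly fewer colors are possible in the same time. We show that
they are. For every fixed $\eps>0$ and all $\alpha$, we obtain an
$O(\alpha^{1+\eps})$-coloring in $O(\log n)$ rounds.

Our main tool is a deterministic substitute for the random vertex partition of
Bera, Chakrabarti, and Ghosh. It fixes the bits of the vertex labels in a
pipeline. It also speeds up colorings with smaller palettes: we obtain
$(2+\eps)\alpha$ colors in $O(\log\alpha\,(\log\log\alpha)^3\log n)$ rounds and
$\Delta+1$ colors in $O(\log^{3/2}\Delta\,(\log\log\Delta)^2\log n)$ rounds.
These improve the $O(\log^3\alpha\log n)$ and $O(\log^2\Delta\log n)$ bounds of
Ghaffari and Kuhn. All our algorithms use $O(\log n)$-bit messages.
\end{abstract}

\section{Introduction}

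Graph coloring is a basic symmetry-breaking task in distributed computing,
where it models the assignment of time slots or frequencies to the nodes of a
network. The network is an $n$-vertex graph $G=(V,E)$. Vertices talk to their
neighbors in synchronous rounds, and adjacent vertices must end up with
different colors. The classical target is $\Delta+1$ colors, where $\Delta$ is
the maximum degree. For sparse graphs a better benchmark is the
\emph{arboricity} $\alpha$, the least number of forests that cover $E$: every
graph is $2\alpha$-colorable, however large $\Delta$ may be.

Barenboim and Elkin~\cite{BE10} gave a deterministic algorithm that uses
$O(\alpha^2)$ colors and $O(\log n)$ rounds. They later reached
$O(\alpha^{1+\eps})$ colors, at the price of $O(\log\alpha\log n)$
rounds~\cite{BE11}. Their monograph asks whether one can use significantly
fewer than $\alpha^2$ colors in deterministic $O(\log n)$
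time~\cite[Open Problem~11.10]{BE13}. Ghaffari and Lymouri~\cite{GL17} answered
the randomized version of the question. To our knowledge, the deterministic
version has remained open.

In this work, we answer it affirmatively. We start from the \emph{low
degeneracy partition} (LDP) of Bera, Chakrabarti, and Ghosh~\cite{BCG20}. Their
idea is to fix an ordering in which every vertex has few later neighbors, and
to label the vertices at random from a set of size $k$. Each vertex then shares
its label with about a $1/k$ fraction of its later neighbors. We show that this
$1/k$ share can be enforced deterministically, on a weighted average, in about
$\log k$ rounds. We also show that, with the right weights on the ordering,
such an average is enough.

\subsection{Our Results and Techniques}

\mypar{Algorithms}
Table~\ref{tab:results} lists our results next to the closest earlier ones. The
first is one end of a tradeoff (Theorem~\ref{thm:tradeoff}): $O(\alpha K)$
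colors take $O(\rho\log^3(2\rho)\log n)$ rounds, where
$\rho=1+\log\alpha/\log K$. Since $\alpha\le\Delta$, it also gives the first
deterministic $O(\Delta^{1+\eps})$-coloring in $O(\log n)$ rounds for all
$\Delta$ that we know of.

\begin{table}[ht]
\centering\small
\begin{tabular}{ccc}
\toprule
\bf Number of Colors & \bf Rounds & \bf Source\\
\midrule
$O(\alpha^2)$ & $O(\log n)$ & \cite{BE10}\\
$O(\alpha^{1+\eps})$ & $O(\log\alpha\log n)$ & \cite{BE11}\\
$O(\alpha^{1+\eps})$ & $O(\log n)$ & Corollary~\ref{cor:main}\\
\midrule
$\lceil(2+\eps)\alpha\rceil$ & $O(\log^3\alpha\log n)$ & \cite{GK21}\\
$\lceil(2+\eps)\alpha\rceil$ & $O(\log\alpha\,(\log\log\alpha)^3\log n)$ & Theorem~\ref{thm:mad}\\
\midrule
$\Delta+1$ & $O(\log^2\Delta\log n)$ & \cite{GK21}\\
$\Delta+1$ & $\widetilde O(\log^{5/3}n)$, with unbounded messages & \cite{GG24}\\
$\Delta+1$ & $O(\log^{3/2}\Delta\,(\log\log\Delta)^2\log n)$ & Theorem~\ref{thm:delta}\\
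$\lceil(1+\eps)\Delta\rceil$ & $O(\log\Delta\,(\log\log\Delta)^3\log n)$ & Theorem~\ref{thm:mad}\\
\bottomrule
\end{tabular}
\caption{Deterministic distributed coloring, for fixed $\eps>0$ and
$\alpha,\Delta\ge4$. The notation $\widetilde O$ hides powers of $\log\log n$.}
\label{tab:results}
\end{table}

The main new idea concerns how labels are chosen. Suppose they are fixed one
bit at a time. Each bit should halve the weight of the edges whose endpoints
still agree. Known methods fix a bit with relative error $\eta$ in about
$1/\eta$ rounds, so a constant total error costs about $\log^2k$ rounds. We
observe that the error comes only from neighbors that fix \emph{the same
position} at the same time. If $u$ is ahead of $v$, then $v$ can do the halving
on its own, with no error, whatever $u$ is doing meanwhile. We therefore run
groups of vertices in a pipeline, and regroup them recursively. This gives the
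Partition Theorem (Theorem~\ref{thm:partition}).

An average guarantee leaves some edges monochromatic. We attach weights to the
vertices and repeatedly relabel the lighter endpoints of such edges. With
$\alpha^{1+\eps}$ labels, one repetition costs $O(\log\alpha)$ rounds and shrinks
the weight of the unfinished vertices by a factor $\alpha^{\Omega(\eps)}$. The
total is then $O(\log n)$ rounds.

With only $\Delta+1$ colors, vertices have different lists, and the moves of a
vertex that is ahead do matter. We use a potential that drops whenever they
matter much. This makes the pipelining error quadratic in $\eta$.

\mypar{Lower Bounds}
We prove no new lower bounds. Section~\ref{sec:lb} recalls why $O(\log n)$
rounds is optimal for fixed $\alpha$, and says what remains open.

\subsection{Related Work and Comparisons}

\mypar{Deterministic Coloring}
Kuhn~\cite{Kuhn20} obtained about $2\alpha$ colors in
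$2^{O(\sqrt{\log\alpha})}\log^2n$ rounds, which Ghaffari and Kuhn~\cite{GK21}
improved as shown in Table~\ref{tab:results}. With unbounded messages, two
other bounds for $\Delta+1$ colors are incomparable with ours. The bound
$O(\sqrt{\Delta\log\Delta}+\log^*n)$~\cite{FHK16,MT20} is better for $\Delta$
up to about $\log^2n$. The bound of Ghaffari and Grunau~\cite{GG24} is better
once $\log\Delta$ exceeds about $\log^{4/9}n$. Neither gives $O(\log n)$ rounds
for all $\Delta$.

\mypar{Local Rounding}
The work closest to ours is the local rounding method of
\cite{Fischer17,GK21,FGGKR23}. We take from it the use of weighted defective
colorings~\cite{Kuhn09,KS18} to run the method of conditional expectations in
parallel. Lemmas~\ref{lem:reduce}, \ref{lem:few} and~\ref{lem:round} are
variants of tools from these papers, proved here in the forms we need. Fixing
colors bit by bit goes back to Luby~\cite{Luby93}, and was used in distributed
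coloring by Bamberger, Kuhn, and Maus~\cite{BKM20}. Our contribution is the
pipeline and its analysis, which also avoids paying a $\log^*$ term for each
bit.

\mypar{The LDP Technique}
Random partitions in the style of~\cite{BCG20} also appear in recent massively
parallel algorithms~\cite{GG26,MPS26}. All of these uses are randomized and
rely on concentration bounds. Our weights refine the peeling procedure
of~\cite{BE10}, and weights that favor the upper layers of a peeling appear
in~\cite{GK21}. Relabeling an endpoint of each violated edge resembles
Moser--Tardos resampling~\cite{MT10}.

\section{Preliminaries}

We work in the CONGEST model. Vertices have distinct $O(\log n)$-bit
identifiers, an edge carries $O(\log n)$ bits per round in each direction, and
local computation is free. All vertices know $n\ge2$ and the parameters named
in each theorem. Logarithms are to base $2$. Edge weights are nonnegative and
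known to both endpoints, and $w(F)$ is the total weight of a set $F$.

The \emph{maximum average degree} $\mad(G)$ is the maximum of $2|E(G[S])|/|S|$
over nonempty $S\subseteq V$. It is at most $\min\{\Delta,2\alpha\}$. Applying
the definition to the sets $\{v:y_v>t\}$ and integrating over $t\ge0$ gives the
following.

\begin{fact}\label{fact:level}
For nonnegative reals $(y_v)_{v\in V}$, we have
$2\sum_{uv\in E}\min\{y_u,y_v\}\le\mad(G)\sum_v y_v$. \qed
\end{fact}

\begin{fact}[Linial~\cite{Linial92}; oriented form in~\cite{BE10}]\label{fact:linial}
Given a proper $q$-coloring and an orientation with out-degrees at most
$d\ge1$, a proper $O(d^2)$-coloring can be computed deterministically in
$O(1+\log^*q)$ rounds with $O(\log q)$-bit messages. \qed
\end{fact}

We need two ways of shrinking a coloring at the expense of a little weight.
For integers $m\ge6$ and $i\ge0$, put
\[
  \theta_i=2^{-m-2^i},\qquad b_i=4(m+2^i).
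\]
A \emph{$b$-bit coloring} is one whose colors are binary strings of length $b$.

\begin{lemma}\label{lem:reduce}
Given a proper $b_{i+1}$-bit coloring of a weighted graph $(U,F)$, two rounds
suffice to compute a $b_i$-bit coloring whose monochromatic edges weigh at most
$\theta_i\,w(F)$.
\end{lemma}
\begin{proof}
Put $a=m+2^i\ge7$ and $b=b_{i+1}\le8a$. Fix a prime $p\in[b2^a,b2^{a+1}]$. Then
$p\le16a2^a\le2^{2a}$. Read the color of $v$ as the coefficients of a polynomial
$f_v$ over $\FF_p$ of degree less than $b$. The polynomials of adjacent
vertices agree on fewer than $b$ points. So $v$ can pick $z_v\in\FF_p$ such
that the edges $uv$ with $f_u(z_v)=f_v(z_v)$ carry at most a $b/p\le\theta_i$
fraction of the weight at $v$. Its new color is $(z_v,f_v(z_v))$, which fits in
$4a$ bits. A monochromatic edge is counted at both of its endpoints, so the
bound follows by summing over $v$. One round exchanges the old colors and one
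the new.
\end{proof}

\begin{lemma}\label{lem:few}
Given a proper $b_i$-bit coloring of a weighted graph $(U,F)$, in $O(i+2^m)$
rounds one can compute a coloring with at most $2^{m+2}$ colors whose
monochromatic edges weigh at most $2^{3-m}w(F)$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:reduce} with indices $i-1,\dots,0$, deleting the
monochromatic edges each time. The deleted weight is at most
$\sum_j\theta_j\,w(F)\le2^{-m}w(F)$. The remaining graph has a proper coloring
with at most $2^{4(m+1)}$ colors.

We finish with a locally iterative step, as in~\cite{BEG18,GK21}. Fix a prime
$p\in[2^{m+1},2^{m+2}]$, and identify the colors with distinct monic polynomials
of degree $4$ over $\FF_p$. Let $f_v$ be the polynomial of $v$, and $w_v$ the
remaining weight at $v$. In round $t\in\FF_p$, an uncommitted vertex $v$
\emph{conflicts} with each uncommitted neighbor $u$ having $f_u(t)=f_v(t)$, and
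with each neighbor already committed to the color $f_v(t)$. It commits to
$f_v(t)$ if these edges weigh at most $7w_v/p$.

A neighbor causes at most three conflicts of the first kind and four of the
second, so $v$ commits in one of the $p$ rounds. A monochromatic edge is a
conflict for whichever endpoint commits last (for both, in a tie). Hence the
monochromatic edges weigh at most $14w(F)/p\le7\cdot2^{-m}w(F)$.
\end{proof}

\section{A Generic Framework for Coloring}

The framework has two parts. The first is a routine that labels vertices almost
as well as a uniformly random labeling does in expectation. The second turns
any such routine into a proper coloring.

\subsection{A Deterministic Partition and its Application}

\begin{definition}
An \emph{instance} over a set of $k$ labels consists of a set $U\subseteq V$, a
set $F$ of weighted edges of $G[U]$, and a set $P$ of weighted \emph{pins}. A
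pin has an \emph{owner} in $U$ and a \emph{target} label, and is known to its
owner. A labeling of $U$ \emph{violates} an edge whose endpoints have the same
label, and a pin whose owner has the target label. Its \emph{cost} is the total
weight violated.
\end{definition}

Pins represent neighbors whose labels are decided elsewhere. A uniformly random
labeling has expected cost $(w(P)+w(F))/k$.

\begin{theorem}[Partition Theorem]\label{thm:partition}
Let $k=c2^\ell$ for integers $c\ge1$ and $\ell\ge0$. Let $L=2^R>\ell$ be a power
of two, let $r\in\{0,\dots,R\}$, and let $\delta\in(0,1]$. Suppose $G$ comes with
a proper coloring using at most $2^{8L}$ colors. Then, for any instance over
$k$ labels, a deterministic algorithm finds a labeling of cost at most
\[
  \frac{w(P)+\lambda\,w(F)}{k},\qquad\text{where }\lambda=(1+\delta)^{L/2^r}.
\]
It takes $O(L(r+1)^3c/\delta)$ rounds and uses messages of
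$O(L+\log(c/\delta))$ bits.
\end{theorem}

Thus $r=R$ gives loss $1+\delta$ in $O(L\log^3(2L))$ rounds for constant $c$ and
$\delta$. A constant $r$ gives a small exponential loss in $O(L)$ rounds. The
proof is in Section~\ref{sec:proof}. To apply the theorem, we need a weighted
version of a degeneracy ordering.

\begin{lemma}\label{lem:weights}
Let $\mu\ge\max\{1,\mad(G)\}$, let $\gamma\in(0,1]$, and put $D=(1+\gamma)^2\mu$.
In $O(\gamma^{-1}\log(2n/\gamma))$ rounds one can compute weights $y_v\ge1$,
known to $v$ and its neighbors, such that $\sum_vy_v\le2n/\gamma$ and
\begin{equation}\label{eq:weights}
  \sum_{u\in N(v)}\min\{y_u,y_v\}\le Dy_v\qquad\text{for every }v\in V.
\end{equation}
\end{lemma}
\begin{proof}
Start with all weights equal to $1$. In each round, every unfrozen vertex that
satisfies~\eqref{eq:weights} freezes and tells its neighbors. The vertices
still unfrozen then multiply their weights by $1+\gamma$. When $v$ freezes, each
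neighbor is either frozen or has weight $y_v$. So the left side
of~\eqref{eq:weights} never changes again, and the inequality persists.

Consider the weights at the start of any round. A vertex with $y_v>1$ failed to
freeze at weight $y_v/(1+\gamma)$. Since weights only grow, its left side
in~\eqref{eq:weights} now exceeds $Dy_v/(1+\gamma)=(1+\gamma)\mu y_v$. Summing
over these vertices and using Fact~\ref{fact:level},
\[
  (1+\gamma)\mu\Bigl(\sum_vy_v-n\Bigr)\le\mu\sum_vy_v .
\]
Hence $\sum_vy_v\le2n/\gamma$ at all times. A vertex unfrozen after $t$ rounds
has weight $(1+\gamma)^t$, which bounds the number of rounds.
\end{proof}

Order the vertices by weight, breaking ties by identifier.
By~\eqref{eq:weights}, each vertex has at most $D$ later neighbors. So
Fact~\ref{fact:linial} gives a proper $O(\mu^2)$-coloring in $O(\log^*n)$ further
rounds. This \emph{auxiliary coloring} is computed once, and is the one we
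supply to Theorem~\ref{thm:partition}.

\begin{lemma}\label{lem:repair}
Let the weights be as in Lemma~\ref{lem:weights}. Suppose a routine solves
every instance over $k$ labels with cost at most $(w(P)+\lambda w(F))/k$, where
$\lambda\ge1$ and $\omega:=\lambda D/k<1$. Then
$\lfloor\log(2n/\gamma)/\log(1/\omega)\rfloor+1$ calls to it, each followed by
one extra round, produce a proper $k$-coloring of $G$.
\end{lemma}
\begin{proof}
We maintain a set $U$, initially $V$, such that $G-U$ is properly colored. Give
each edge $uv$ the weight $\min\{y_u,y_v\}$. Let $F$ consist of all edges inside
$U$. Turn each edge $uv$ with $v\in U$ and $u\notin U$ into a pin of the same
weight, owned by $v$, whose target is the color of $u$. Call the routine and
use its labels as the colors on $U$.

The monochromatic edges of $G$ are now exactly the violated edges and pins. Let
$U'$ consist of the earlier endpoint of each of them. Then $G-U'$ is properly
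colored. The weight of an edge is the weight of its earlier endpoint, so
\[
  \sum_{v\in U'}y_v\le\cost
  \le\frac{\lambda}{k}\sum_{v\in U}\sum_{u\in N(v)}\min\{y_u,y_v\}
  \le\omega\sum_{v\in U}y_v .
\]
Vertices learn their neighbors' labels during the call (as they do in our
routine), and announce membership in $U'$ in the extra round. Now repeat with
$U'$. The weight of $U$ starts at no more than $2n/\gamma$, and $U$ is empty once
its weight is below $1$.
\end{proof}

\subsection{Proof of the Partition Theorem}\label{sec:proof}

Write labels as strings of length $L$. Position $1$ has an alphabet of size $c$,
the next $\ell$ positions are binary, and the rest have an alphabet of size $1$.
A \emph{block of height $i$} is one of the $L/2^i$ consecutive intervals of $2^i$
positions. The number $k_B$ of strings on such a block $B$ is at most
$c2^{2^i}$. Put $\nu=r+1$, and let $m$ be the least integer such that
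\[
  \eta:=16c\,2^{-m}\le\frac{\delta}{8\nu^2}.
\]
Then $m\ge7$ and $2^m=O(c\nu^2/\delta)$. Define $\lambda_0=1+\eta$ and
\[
  \lambda_i=\begin{cases}
    1+(\frac12+\eta)(\lambda_{i-1}^2-1)+\eta, & 1\le i\le r,\\[2pt]
    \lambda_{i-1}^2+\eta, & r<i\le R.
  \end{cases}
\]

\mypar{One Position}
The procedure \Greedy{} handles an instance whose labels are single symbols
from an alphabet of size $h$, given a proper $b_i$-bit coloring of $(U,F)$. It
applies Lemma~\ref{lem:few} and then visits the resulting color classes, one
per round. A vertex considers its pins and its edges to earlier classes. It
picks the symbol that violates the least weight among these, and sends it to
all its neighbors in $G$. The chosen symbol violates at most a $1/h$ fraction
of the weight considered. Only edges inside a class are never considered, so
\begin{equation}\label{eq:greedy}
  \cost\le\frac{w(P)+w(F)}{h}+2^{3-m}w(F).
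\end{equation}
This takes $O(i+2^m)$ rounds.

\mypar{The Recursion}
The procedure $\Lab_i$ receives an instance whose labels are the strings on a
block $B$ of height $i$, together with a proper $b_{i+1}$-bit coloring of $(U,F)$.
If $i=0$, it runs \Greedy. Otherwise it does the following.
\begin{enumerate}
\item Apply Lemma~\ref{lem:reduce}. Let $F_0$ be the set of edges that become
monochromatic, and put $F_1=F\setminus F_0$. The new $b_i$-bit coloring is
proper on $F_1$, and is passed to all the calls below.
\item If $i>r$, run $\Halves_i$ on $(U,F_1,P)$.
\item If $i\le r$, run \Greedy{} with two symbols and no pins on $(U,F_1)$. This
splits $U$ into \emph{leaders} $U_0$ and \emph{followers} $U_1$. For each edge
$uv\in F_1$ with $u\in U_0$ and $v\in U_1$, give $v$ a new pin of the same weight
whose target is the string that $u$ will choose on $B$. Run $\Halves_i$
separately on $U_0$ and $U_1$, each with its own pins and its internal edges
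from $F_1$.
\end{enumerate}
The procedure $\Halves_i$ splits $B$ into blocks $B'$ and $B''$ of height $i-1$.
On an instance $(U,F,P)$, it first calls $\Lab_{i-1}$ on $B'$, with the edge
weights multiplied by $\lambda_{i-1}$ and the pin weights unchanged. Let $F'$ and
$P'$ be the edges and pins violated on $B'$. It then calls $\Lab_{i-1}$ on $B''$
with the instance $(U,F',P')$ and the unmultiplied weights.

Our algorithm is $\Lab_R$. The given coloring is a valid input, since
$b_{R+1}\ge8L$. We bound the cost first, imagining that the leaders finish
before the followers start. We then show that the followers need not wait that
long.

\begin{lemma}\label{lem:cost}
The output of $\Lab_i$ satisfies $k_B\cdot\cost\le w(P)+\lambda_iw(F)$.
Moreover, $\lambda_R\le(1+\delta)^{L/2^r}$.
\end{lemma}
\begin{proof}
For $i=0$, use~\eqref{eq:greedy} and $2^{3-m}k_B\le\eta$. Let $i\ge1$ and write
$\lambda=\lambda_{i-1}$. An edge or pin is violated on $B$ exactly when it is
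violated on both halves. By induction, $\Halves_i$ on an instance $(U,F,P)$
therefore achieves
\begin{equation}\label{eq:halves}
  k_{B'}k_{B''}\cdot\cost
  \le k_{B'}\bigl(w(P')+\lambda w(F')\bigr)
  \le w(P)+\lambda^2w(F).
\end{equation}
The edges set aside in Step~1 satisfy
$k_B\,w(F_0)\le k_B\theta_i\,w(F)\le\eta\,w(F)$. For $i>r$, adding this
to~\eqref{eq:halves} proves the claim.

For $i\le r$, let $F_{\rm in}$ consist of the edges of $F_1$ inside $U_0$ or inside
$U_1$. By~\eqref{eq:greedy}, $w(F_{\rm in})\le(\frac12+\eta)w(F)$. Every other
edge of $F_1$ is violated exactly when its new pin is. Applying
\eqref{eq:halves} to both groups gives
\[
  k_B\cdot\cost\le\eta\,w(F)+w(P)+w(F_1\setminus F_{\rm in})+\lambda^2w(F_{\rm in})
  \le w(P)+\lambda_iw(F).
\]

It remains to estimate $\lambda_R$. Put $\xi_i=\lambda_i-1$. Then $\xi_0=\eta$, and
for $1\le i\le r$,
\[
  \xi_i=(1+2\eta)(1+\xi_{i-1}/2)\,\xi_{i-1}+\eta .
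\]
We claim that $\xi_i\le2\nu\eta$ for $i\le r$. Suppose this holds for all $j<i$.
Then $\xi_j\le1/(4\nu)$, so $(1+2\eta)(1+\xi_j/2)\le e^{1/(2\nu)}$. Hence
$\xi_i\le\eta\sum_{j=0}^ie^{j/(2\nu)}\le2\nu\eta$, as claimed. It follows that
$\lambda_r+\eta\le1+\delta$. For $i>r$ we have
$\lambda_i+\eta=\lambda_{i-1}^2+2\eta\le(\lambda_{i-1}+\eta)^2$, and so
$\lambda_R\le(1+\delta)^{2^{R-r}}$.
\end{proof}

\mypar{The Pipeline}
Pad every subroutine to a fixed number of rounds. Let $\sigma=O(2^m)$ be the
duration of $\Lab_0$. For $1\le i\le r$, let $a_i=O(i+2^m)$ be the time taken by
Step~1 and by the split in Step~3. Define
\[
  t_0=\sigma,\qquad t_i=a_i+2^{i-1}\sigma+2t_{i-1}\quad(1\le i\le r).
\]

\begin{lemma}\label{lem:time}
For $i\le r$ there are deadlines $e_i(j)$, depending only on $i$ and on the
offset of position $j$ in its block, with $e_i(j)+2^i\sigma\le t_i$ and the
following property. Suppose that, for each $j$, the owners of the pins know
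symbol $j$ of their targets by the end of round $e_i(j)$. Then $\Lab_i$ can be run
in $t_i$ rounds, and each vertex of $U$ has sent its symbol $j$ to all its
neighbors by the end of round $e_i(j)+2^i\sigma$.
\end{lemma}
\begin{proof}
For $i=0$, take $e_0=0$. Let $i\ge1$. The procedure $\Halves_i$ takes $2t_{i-1}$
rounds, with deadlines $e'(j)=e_{i-1}(j)$ on $B'$ and $e'(j)=t_{i-1}+e_{i-1}(j)$
on $B''$. Indeed, when its first call ends, all symbols on $B'$ have arrived, so
every vertex knows its part of $F'$ and $P'$. Its output symbol $j$ is sent by
round $e'(j)+2^{i-1}\sigma\le2t_{i-1}$.

Step~1 and the split do not look at the pins, and they end with round $a_i$.
Start the leaders at that point, and start the followers $2^{i-1}\sigma$ rounds
later. Put $e_i(j)=a_i+e'(j)$. The old pins meet the deadlines of both groups.
The leaders send symbol $j$ by round $e_i(j)+2^{i-1}\sigma$, which is exactly the
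followers' deadline for it. So the new pins are also on time. The followers
send symbol $j$ by round $e_i(j)+2^i\sigma\le t_i$, and they finish by round $t_i$.
\end{proof}

The leaders use no information from the followers, and every symbol arrives
before it is used. So the pipelined execution has the output analyzed in
Lemma~\ref{lem:cost}. Unrolling the recurrence,
\[
  \frac{t_r}{2^r}=\sigma+\sum_{i=1}^r\Bigl(\frac{a_i}{2^i}+\frac\sigma2\Bigr)=O(\nu2^m).
\]
At heights $i>r$, all targets are known from the start, and the running time
satisfies $t_i=2+2t_{i-1}$. Hence $t_R=O(L\nu2^m)=O(L\nu^3c/\delta)$.

In any round, a vertex takes part in at most one subroutine. It sends only a
color of at most $b_{R+1}$ bits, or a symbol tagged with its position. Weights
are never sent, since all vertices know the multipliers $\lambda_i$. This proves
Theorem~\ref{thm:partition}. \qed

\section{Specific Distributed Algorithms for Coloring}

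In the first two subsections, all vertices know a bound $\mu\in[1,n]$ with
$\mu\ge\mad(G)$. For example, $\mu$ can be $\min\{2\alpha,n\}$ or $\Delta$. When we
apply Theorem~\ref{thm:partition}, $L$ is the least power of two exceeding $\ell$
for which the auxiliary coloring has at most $2^{8L}$ colors. Thus
$L=O(\ell+\log2\mu)$. We have not tried to optimize the lower-order factors.

\subsection{Coloring in Logarithmic Time}

\begin{theorem}\label{thm:tradeoff}
Let $K\in[4,4n]$ and $\rho=1+\log\mu/\log K$. A deterministic CONGEST algorithm
colors $G$ with fewer than $8\mu K$ colors in $O(\rho\log^3(2\rho)\log n)$ rounds.
\end{theorem}
\begin{proof}
Apply Lemma~\ref{lem:weights} with $\gamma=1$, so that $D=4\mu$, and compute the
auxiliary coloring. This takes $O(\log n)$ rounds. Let $k=2^\ell$ be the power of
two in $[4\mu K,8\mu K)$. Then $L=O(\rho\log K)$.

Take $c=\delta=1$, and let $r\ge0$ be least such that $L/2^r\le\frac12\log K$. Since
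$K\ge4$, we have $r\le R$, and by minimality $2^r=O(\rho)$.
Theorem~\ref{thm:partition} gives $\lambda\le\sqrt K$ in
$O(\rho\log K\log^3(2\rho))$ rounds. In Lemma~\ref{lem:repair} we then have
$\omega\le1/\sqrt K$, so $O(\log n/\log K)$ calls suffice.
\end{proof}

Taking $K=4\mu^\eps$ gives $\rho\le1+1/\eps$, and answers the question of
Barenboim and Elkin.

\begin{corollary}\label{cor:main}
For every $\eps\in(0,1]$, a deterministic CONGEST algorithm that is given $\alpha$
colors any graph of arboricity at most $\alpha$ with $O(\alpha^{1+\eps})$ colors in
$O(\eps^{-1}\log^3(2/\eps)\log n)$ rounds. \qed
\end{corollary}

\subsection{Coloring with About $\mad(G)$ Colors}

\begin{theorem}\label{thm:mad}
For $\eps\in[1/n,1]$, a deterministic CONGEST algorithm colors $G$ with
$\lceil(1+\eps)\mu\rceil$ colors in
$O\bigl(\eps^{-3}\log(2\mu)\,(\log\log4\mu)^3\log n\bigr)$ rounds.
\end{theorem}
\begin{proof}
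Put $k^*=\lceil(1+\eps)\mu\rceil$ and $\gamma=\delta=\eps/16$. Let $\ell\ge0$ be least
such that $c:=\lfloor k^*/2^\ell\rfloor\le32/\eps$, and put $k=c2^\ell\le k^*$. If
$\ell=0$ then $k=k^*$. Otherwise $2^\ell<\eps k^*/16$. In both cases
$k\ge(1-\eps/16)k^*$.

Take $r=R$, so that $\lambda=1+\delta$. Then
\[
  \omega=\frac{\lambda D}{k}\le\frac{(1+\eps/16)^3}{(1-\eps/16)(1+\eps)}
  \le\frac{1+\eps/2}{1+\eps}\le1-\frac\eps4 .
\]
Lemma~\ref{lem:repair} therefore makes $O(\eps^{-1}\log n)$ calls. Each takes
$O(\eps^{-2}L\log^3(2L))$ rounds, where $L=O(\log2\mu)$. The
$O(\eps^{-1}\log n)$ rounds for Lemma~\ref{lem:weights} are dominated by this.
\end{proof}

\subsection{Coloring with $\Delta+1$ Colors}

With $\Delta+1$ colors, a vertex must choose from the list of colors not yet
taken by its neighbors. Its bits are then biased, and a leader's bits affect
how likely a follower is to collide with it. We handle this with a single
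level of pipelining and a different potential.

\begin{theorem}\label{thm:delta}
Given a bound $\Delta\in[4,n]$ on the maximum degree, a deterministic CONGEST
algorithm computes a $(\Delta+1)$-coloring in
$O(\log^{3/2}\Delta\,(\log\log\Delta)^2\log n)$ rounds.
\end{theorem}

Put $s=\lceil\sqrt{\log(\Delta+1)}\,\rceil\ge2$, and write colors as binary strings
of length $s^2$. Compute once a proper $O(\Delta^2)$-coloring by
Fact~\ref{fact:linial}. It is a $b_i$-bit coloring for some $i=O(\log s)$. So
Lemma~\ref{lem:few} has the following consequence, for any edge weights and any
$\theta\in(0,1]$.
\begin{quote}
$(\ast)$\quad In $O(1/\theta+\log s)$ rounds, we can split the vertices into
$O(1/\theta)$ classes so that at most a $\theta$ fraction of the weight lies inside
classes.
\end{quote}
The next lemma is a form of local rounding~\cite{GK21,FGGKR23} for objectives
with signed terms.

\begin{lemma}\label{lem:round}
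Let $(x_v)$ be independent random bits whose probabilities are multiples of
$2^{-T}$ and are known to the neighbors. Let
$\Gamma(x)=\sum_vf_v(x_v)+\sum_{uv\in E}g_{uv}(x_u,x_v)$, where the real function
$f_v$ is known to $v$, and the real function $g_{uv}$ is known to $u$ and $v$. For
$\eta\in(0,1]$, in $O(T(T/\eta+\log s))$ rounds one can find an outcome $\hat x$ of
positive probability with
\[
  \Gamma(\hat x)\le\EE\,\Gamma+\eta\sum_{uv\in E}\EE\,|g_{uv}| .
\]
\end{lemma}
\begin{proof}
There are $T$ stages. In stage $t$, put $h=2^{t-1-T}$. Each probability
$\Pr[x_v=1]$ that is an odd multiple of $h$ is changed by $\chi_vh$, for a sign
$\chi_v\in\{\pm1\}$. Probabilities $0$ and $1$ never change, and at the end all
probabilities are $0$ or $1$. Let $\EE_t$ denote expectation after stage $t$. Put
$A=\sum_{uv}|g_{uv}|$ and $\kappa_t=\eta(T-t)/T$.

Expectations are multilinear in the probabilities, so
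\[
  (\EE_t-\EE_{t-1})(\Gamma+\kappa_tA)=\sum_vl_v\chi_v+\sum_{uv}J_{uv}\chi_u\chi_v,
\]
where the sums are over changing vertices and the edges between them, and the
coefficients are known locally. The coefficient $J_{uv}$ is $h^2$ times a signed
sum of the four values of $g_{uv}+\kappa_t|g_{uv}|$. Each of the four outcomes has
probability at least $h^2$ before the stage. Hence
$|J_{uv}|\le2\,\EE_{t-1}|g_{uv}|$.

Apply $(\ast)$ with weights $|J_{uv}|$ and $\theta=\eta/(2T)$, and visit the classes
in order. Vertex $v$ picks $\chi_v$ so that $\chi_v(l_v+\sum_uJ_{uv}\chi_u)\le0$,
where $u$ ranges over its changing neighbors in earlier classes. Only edges
inside classes are unaccounted for, so the total change is at most
$(\eta/T)\,\EE_{t-1}A$. Therefore
$\EE_t(\Gamma+\kappa_tA)\le\EE_{t-1}(\Gamma+\kappa_{t-1}A)$. Chain these
inequalities, and use $\kappa_0=\eta$ and $\kappa_T=0$.
\end{proof}

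\begin{proof}[Proof of Theorem~\ref{thm:delta}]
Let $U$ be the set of uncolored vertices. The \emph{list} of $v\in U$ consists of
the colors not used by its colored neighbors, so it has more than
$\deg_{G[U]}(v)$ elements. We describe a phase that colors a constant fraction
of $U$ in $O(s^3\log^2s)$ rounds. Then $O(\log n)$ phases prove the theorem.

\mypar{The Potential}
Let $N_v(z)$ be the number of colors with prefix $z$ in the list of $v$. Each
$v\in U$ holds a prefix $z_v$ with $N_v(z_v)\ge1$, initially empty and always known
to its neighbors. For an edge $uv$ of $G[U]$ with $|z_u|\ge|z_v|$, define
\[
  \phi_{uv}=\frac{1}{N_v(z_v)}\sqrt{\frac{N_v(z_u)}{N_u(z_u)}}
  \quad\text{if $z_v$ is a prefix of $z_u$,}
\]
and $\phi_{uv}=0$ otherwise. When $|z_u|=|z_v|$, this is symmetric in $u$ and $v$.
Let $\Phi=\sum_{uv}\phi_{uv}$. Initially, the inequality
$1/\sqrt{ab}\le\frac12(1/a+1/b)$ gives $\Phi\le|U|/2$. When all prefixes are
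complete, $\Phi$ is the number of monochromatic edges in $G[U]$.

\mypar{The Schedule}
A phase has $s$ blocks, each of which extends every prefix by $s$ bits. At the
start of a block, apply $(\ast)$ with weights $\phi_{uv}$ and $\theta=1/s$. This
gives classes $1,\dots,W$, with $W=O(s)$. The block then has $W+s-1$ steps. A
vertex in class $j$ \emph{moves}, that is, appends one bit, in each of the steps
$j,\dots,j+s-1$. Call an edge \emph{internal} if its endpoints are in the same
class. On any other edge, call the endpoint in the earlier class the leader,
and the other one the follower. The leader's prefix is never shorter than the
follower's, and it is strictly longer whenever the follower is about to move.

\mypar{One Step}
For a moving vertex $v$ and a bit $x$, put $a_v(x)=N_v(z_vx)/N_v(z_v)$. Let
$T=1+\lceil2\log s\rceil$. Round the smaller of $a_v(0)$ and $a_v(1)$ down to a
multiple of $2^{-T}$, and increase the other accordingly. The resulting
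distribution $\pi_v$ satisfies $\pi_v(x)\le(1+s^{-2})a_v(x)$ for both bits. A
resting vertex has a constant dummy bit. We write $\EE_a$ and $\EE_\pi$ for
expectations under the two product distributions. For a nonnegative function
$f$ of two vertices' bits, $\EE_\pi f\le(1+s^{-2})^2\,\EE_af$.

Put $\eta=1/s$. Let $\Psi=\sum_{uv}w_{uv}\phi_{uv}$, where $w_{uv}=(1+\eta)^j$ for an
internal edge whose endpoints have $j$ moves left in the block, and $w_{uv}=1$
for other edges. We express the value of $\Psi$ after the step as an objective
$\Gamma$ for Lemma~\ref{lem:round}. An edge with $\phi_{uv}=0$ keeps that value, and
an edge with two resting endpoints contributes a constant. Consider any other
edge, with current value $\phi=\phi_{uv}>0$. Below, all functions are set to $0$
on outcomes of probability zero.

\emph{Internal edges.} The step multiplies $\phi$ by
$Z=\mathbf 1[x_u=x_v]/\sqrt{a_u(x_u)a_v(x_v)}$. By Cauchy--Schwarz,
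$\EE_aZ\le\sum_x\sqrt{a_u(x)a_v(x)}\le1$. Set $g_{uv}=w_{uv}\phi Z/(1+\eta)$. This
edge contributes at most $(1+s^{-2})^2w_{uv}\phi$ to the bound in
Lemma~\ref{lem:round}.

\emph{Other edges.} Let $u$ be the leader, and put $\beta(x)=N_v(z_ux)/N_v(z_u)$ if
$u$ moves. The step multiplies $\phi$ by $XY$, where
\[
  X=\sqrt{\frac{\beta(x_u)}{a_u(x_u)}},\qquad
  Y=\frac{\mathbf 1[\,z_vx_v\text{ is a prefix of }z_u\,]}{a_v(x_v)} .
\]
Here $X=1$ if $u$ rests, and $Y=1$ if $v$ rests. Because the leader is strictly
ahead when $v$ moves, $Y$ does not depend on $x_u$. Also $\EE_aY\le1$ and
$\EE_aX^2\le1$. Put $\tau=\EE_a|X-1|$. Then
$\tau^2\le\EE_a(X-1)^2\le2-2\,\EE_aX$, and so
\begin{equation}\label{eq:quadratic}
  \EE_aX+\eta\tau\le1-\frac{\tau^2}{2}+\eta\tau\le1+\frac{\eta^2}{2}.
\end{equation}
Add $\phi Y$ to $f_v$, and set $g_{uv}=\phi Y(X-1)$. By independence
and~\eqref{eq:quadratic}, this edge contributes
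\[
  \phi\,\EE_\pi\bigl[Y\,(X+\eta|X-1|)\bigr]\le(1+s^{-2})^2(1+\eta^2/2)\,\phi
\]
to the bound in Lemma~\ref{lem:round}.

The functions for an edge are determined by a constant number of values of
$N_u$ and $N_v$, which the endpoints exchange in $O(1)$ rounds. We choose the bits
by Lemma~\ref{lem:round}. The outcome has positive probability, so
$N_v(z_v)\ge1$ is preserved. By the two bounds above, $\Psi$ grows by a factor of
at most $e^{3/s^2}$. The step takes $O(s\log^2s)$ rounds.

\mypar{Completing the Phase}
At the start of a block, internal edges carry at most $\Phi/s$, and their
weights are $(1+1/s)^s\le e$. So $\Psi\le(1+2/s)\Phi$. At the end of the block,
$\Psi=\Phi$. A block has $O(s)$ steps, so it multiplies $\Phi$ by $e^{O(1/s)}$. After
all $s$ blocks, each $v\in U$ holds a color from its list, and at most $C|U|$ edges
of $G[U]$ are monochromatic, for an absolute integer constant $C\ge1$.

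At least half the vertices of $U$ meet at most $4C$ monochromatic edges. Let $H$
be the graph of monochromatic edges on these vertices. Color $H$ with $O(1)$
colors by Fact~\ref{fact:linial}, in $O(\log^*\Delta)$ rounds, and sweep the color
classes to get a maximal independent set of $H$. This set has at least
$|U|/(8C+2)$ vertices. They keep their colors, which creates no conflict. The
phase has $O(s^2)$ steps, so it takes $O(s^3\log^2s)$ rounds in total.
\end{proof}

The proof applies without change to $(\deg+1)$-list coloring when the colors
come from a universe of size $\Delta^{O(1)}$.

\section{Lower Bounds and Limitations}\label{sec:lb}

Linial's lower bound~\cite{Linial92} implies that coloring $n$-vertex forests
with $q$ colors takes $\Omega(\log n/\log q)$ rounds, even with unbounded messages
(see~\cite{BE10}). So the running time in Corollary~\ref{cor:main} is optimal for
every fixed $\alpha$. For growing $\alpha$, it is within a factor $O(\log\alpha)$ of
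this lower bound. We also cannot set $\eps=0$ in Theorem~\ref{thm:mad}: paths have
$\mad<2$, but $2$-coloring them takes $\Omega(n)$ rounds~\cite{Linial92}.

Our results do not give $O(\alpha)$ colors in deterministic $O(\log n)$ time. With
a constant-factor surplus of colors, Lemma~\ref{lem:repair} may need
$\Theta(\log n)$ calls, and we do not know how to overlap successive calls. Doing
so is a natural route to $O(\Delta)$ colors in $\widetilde O(\log n)$ rounds. It is
also open whether the exponent $3/2$ in Theorem~\ref{thm:delta} can be lowered to
$1$.

\end{document}
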